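\documentclass[letterpaper,12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{proposition}{Proposition}[section]
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\ve{\varepsilon}
\def\p{\partial}
\def\B{\mathcal{B}}
\def\U{\mathcal{U}}
\def\Sc{\mathcal{S}}
\def\C{\mathbf{C}}
\def\qed{\hfill $\Box$\par\medskip}
\def\hd#1{\par\medskip\noindent\textbf{#1}\,}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{center}\Large\bf Superpotentials and the Horowitz--Myers Conjecture\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

This note gives a sharp lower bound for the energy of initial data whose matter may violate the dominant energy condition, as the scalar fields of supergravity do. For smooth initial data $(M^n,g,k)$ put $P=k-(\tr k)g$, $2\mu=\scal+(\tr k)^2-|k|^2$ and $J=\dv P$. We call a smooth function $h>0$ a \emph{superpotential} for the data when
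\begin{equation}\label{sp}
2\big(\mu+J(\nu)\big)+\tfrac{n}{n-1}\,h^2\ \ge\ 2\,|\nabla^\perp h|\quad\mbox{for every unit vector }\nu ,
\end{equation}
where $\nabla^\perp h$ is the part of $\nabla h$ orthogonal to $\nu$. For $h\equiv n-1$ this is the dominant energy condition with cosmological constant $-n(n-1)/2$.

Let $\gamma$ be a translation invariant metric on $\T=S^1\times T^{n-2}$, let $\sigma$ be the length of the circles $S^1\times\{pt\}$, and put $g_0=ds^2+e^{2s}\gamma$. The data have a \emph{solitonic end} when $M$ is connected and orientable, the complement of a compact set is a half cylinder $\{s>const\}\subset\R\times\T$, the projection $\theta=(\theta_1,\dots,\theta_{n-2})$ of this end to $T^{n-2}$ extends smoothly over $M$, and
\begin{equation}\label{as}
\begin{aligned}
g&=g_0+e^{(2-n)s}Q+o_2(e^{-ns}), & h&=n-1+e^{-ns}w+o_1(e^{-ns}),\\
k&=O(e^{-ns}), & P(\p_s,\cdot)&=e^{-ns}(p_0\,ds+e^sp_1)+o(e^{-ns}).
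\end{aligned}
\end{equation}
Here $Q$ is a symmetric tensor, $p_1$ a one-form and $w,p_0$ are functions, all smooth on $\T$. Norms refer to $g_0$, and $o_j$ includes $j$ derivatives. The \emph{energy} is
\[E=\lim_{s\to\infty}2\int_{\{s\}\times\T}e^s(h-H)\,dA=\int_\T(n\tr_\gamma Q+2w)\,dV_\gamma ,\]
with $H$ the mean curvature of $\{s\}\times\T$.

\hd{Theorem (Superpotentials and Energy)} {\itshape For $n\ge3$, let $(M^n,g,k)$ be initial data with a superpotential $h$ and a solitonic end. Then
\begin{equation}\label{main}
E\ \ge\ -\Big(\frac{4\pi}{n\sigma}\Big)^n\,Vol(\T,\gamma).
\end{equation}
The right hand side is the energy of the AdS soliton, which has $k=0$, $h\equiv n-1$.}

\medskip
Horowitz and Myers [HM] conjectured that the soliton is the ground state of IIB supergravity under its boundary conditions. They passed to the vacuum equations, and then to a Riemannian problem, by \emph{assuming} that the remaining fields can only add energy. Brendle and Hung [BH1], [BH2] solved that problem: they proved (\ref{main}), with rigidity, for $k=0$, $h\equiv n-1$ and $n\le7$, under the same topological hypothesis. But supergravity contains tachyonic scalars, whose potential falls below its vacuum value. They allow $\scal<-n(n-1)$ on time-symmetric slices, so no theorem based on the dominant energy condition applies to them. The point of the Theorem is that $h$ may vary. To our knowledge this is new even for $n=3,4$ and $k=0$.

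The proof follows the scheme of Lohkamp [L]. We descend through a chain of Plateau solutions, which may be singular, and carry along a weighted bound on the scalar curvature. The stability inequality leaves room for a Hardy potential, and this potential allows us to discard the singular sets. On the final surface we measure distances in the metric $h^2g$.

\hd{Applications} Let a map $\Phi$ into a Riemannian manifold, with velocity $\dot\Phi$ and potential $\mathcal V$, be coupled to gravity and to further matter $(\mu',J')$:
\[2\mu=|\dot\Phi|^2+|d\Phi|^2+\mathcal V(\Phi)+2\mu',\qquad J=\pm\langle\dot\Phi,d\Phi\rangle+J',\qquad\mu'\ge|J'| .\]
Suppose that the target carries a smooth function $W>0$ with
\begin{equation}\label{bt}
\mathcal V\ \ge\ |\nabla W|^2-\tfrac n{n-1}W^2 .
\end{equation}
This is the condition under which Boucher [Bo] and Townsend [T] proved the stability of the anti-de Sitter vacuum by spinors. That argument is not available for the soliton. Since $2(\mu+J(\nu))\ge|d^\perp\Phi|^2+\mathcal V(\Phi)$ and $|d^\perp\Phi|^2+|\nabla W|^2\ge2|\nabla^\perp (W\circ\Phi)|$, the function $h=W\circ\Phi$ satisfies (\ref{sp}).

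\hd{Corollary 1 (Scalar Fields)} {\itshape If (\ref{bt}) holds, then no initial data with a solitonic end, for $h=W\circ\Phi$, have less energy than the AdS soliton.}

\medskip
The expansion of $h$ in (\ref{as}) admits fields of order $e^{-ns/2}$, hence scalars at the Breitenlohner--Freedman bound. The same computation applies with gauge covariant derivatives when $W$ is gauge invariant.

In the setting of [HM] we have $n=4$. The $SO(6)$ reduction of IIB supergravity on $S^5$ [CLP] consists of the metric, gauge fields, which obey the dominant energy condition, and twenty scalars at that bound. The scalars form a positive symmetric $6\times6$ matrix $T$ with $\det T=1$. The target metric is $\frac14\tr(T^{-1}dT)^2$ and $\mathcal V=\tr T^2-\frac12(\tr T)^2$. For $W=\frac12\tr T$ we get $|\nabla W|^2=\tr T^2-\frac16(\tr T)^2$, so (\ref{bt}) is an equality.

\hd{Corollary 2 (The $SO(6)$ Sector of IIB Supergravity)} {\itshape Initial data of this theory with a solitonic end and $\log T=e^{-2s}T_1+o_1(e^{-2s})$ satisfy
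\[\int_\T\big(4\tr_\gamma Q+\tfrac12\tr T_1^2\big)\,dV_\gamma\ \ge\ -(\pi/\sigma)^4\,Vol(\T,\gamma).\]}
For $k=0$, (\ref{sp}) becomes the inequality familiar from Gromov's $\mu$-bubbles [G].

\hd{Corollary 3 (Variable Curvature Bounds)} {\itshape Inequality (\ref{main}) holds for every $(M,g,h)$ with a solitonic end, $h>0$ and $\scal+\frac n{n-1}h^2-2|\nabla h|\ge0$.}

\hd{Remark} 1. We do not treat the equality case. Nor do we prove the full ten-dimensional conjecture of [HM], which involves modes outside the reduction [CLP].\\
2. Weighted descent goes back to Schoen and Yau [SY1]. Other ways past the singular sets are due to Brendle and Wang [BW] and to Bi and Zhu [BZ]. Bi [Bi] also uses Hardy inequalities for this purpose. We prove the version we need in Ch.3.\\
3. The graphical cut in Ch.2 is borrowed from [BH1], the smoothing of the corner is a variant of Miao's [Mi], and the barriers resemble those of [SY2]. Proposition \ref{mon} is a conformal version of the monotonicity formula of [BH1]. \qed

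\section{The General Setup}

Put $m=-(n\tr_\gamma Q+2w)$ and $m_0=(4\pi/n\sigma)^n$. We assume, contrary to (\ref{main}), that the mean value $\bar m$ exceeds $m_0$, and fix numbers
\[m_0<m'<m_1<m_2<(\bar m+m')/2 .\]
Then we choose a small $\delta>0$ and after that a large $\lambda$. We write
\[R=e^\lambda,\qquad\ve=R^{-n},\qquad H_*=n-1+m_2\,\ve/2 .\]
The symbol $o$ now refers to $\lambda\to\infty$. In this chapter $C$ is independent of $\lambda$ and $\delta$, while $C_\delta$ may depend on $\delta$.

We will cut $M$ near $s=\lambda$ and glue in a model collar, so that the excess of mean curvature turns into a thin layer of large scalar curvature. One linearization controls all changes of the metric. Let $B(s-\lambda,\cdot)$ be a fixed smooth family of symmetric tensors on $\T$. On $|s-\lambda|\le5$, a metric $g_0+\ve e^{2s}B+o_2(\ve)$ has
\begin{equation}\label{lin}
\scal=-n(n-1)-\ve(\p_s^2+n\p_s)\tr_\gamma B+o(\ve).
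\end{equation}
For a fixed function $f_0$ on $\T$, the graph $s=f:=\lambda+R^{2-n}f_0$ has mean curvature
\begin{equation}\label{linH}
n-1+\ve\big(\tfrac12\p_s\tr_\gamma B|_{s=\lambda}-\Delta_\gamma f_0\big)+o(\ve).
\end{equation}
To see this, use the Gauss and Riccati equations of the level sets of $s$. Each derivative along $\T$ gains a factor $1/R$, and $|\nabla f|^2=O(R^{2-2n})=o(\ve)$. We let $f_0$ solve $4\Delta_\gamma f_0=m-\bar m$.

\hd{Definition of $X^-$:} By (\ref{lin}) the given metric has $\scal=-n(n-1)+o(\ve)$ near $s=\lambda$. Averaging (\ref{sp}) over $\pm\nu$ with $\nu\perp\nabla h$ then gives $2nw\ge2n|w|$, that is, $w\ge0$.

Let $\chi_1$ be a fixed nonincreasing function of $s-\lambda$ which falls from $1$ to $0$ on $[\lambda-2,\lambda-1]$. We replace $h$ by $n-1+\chi_1(h-n+1)$. To $g$ we add $qe^{2s}\gamma$, where $q=0$ for $s\le\lambda-2$ and $(n-1)\p_sq=2(\chi_1-1)e^{-ns}w$. Up to $o(\ve)$, for $s\ge\lambda-2$, we get
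\begin{gather*}
\scal+n(n-1)=-2\chi_1'e^{-ns}w,\qquad \tfrac n{n-1}h^2-n(n-1)=2n\chi_1e^{-ns}w,\\
|\nabla h|=(n\chi_1-\chi_1')e^{-ns}w .
\end{gather*}
Thus $\scal+\frac n{n-1}h^2-2|\nabla h|=o(\ve)$ there. Near $s=\lambda$ we now have $h=n-1$, and $\p_s\tr_\gamma B|_{s=\lambda}=m$. We call the new metric $g^-$ and put $X^-=M\setminus\{s>f\}$.

\hd{Definition of $X^+$:} For $c>0$ define $s(c)$ by $4(n-1)e^{ns(c)}=c$, and fix $s(m')<s_e<s_1<s(m_1)$. On $X^+=\{s_e\le s\le f\}\subset\R\times\T$ we take $h=n-1$ and start from the metric
\[ds^2+e^{2s}\big(1-e^{n(s(m')-s)}\big)^{4/n}\gamma .\]
It has $\scal=-n(n-1)$ and $\p_s\tr_\gamma B|_{s=\lambda}=m'$. We adjust it in two steps so that it induces the same metric as $g^-$ on the graph $s=f$. Let $\chi_2(s-\lambda)$ be a fixed cut-off, equal to $1$ near $\lambda$ and supported in $|s-\lambda|<1$.

First we pull back by $(s,x)\mapsto(s+\ve\chi_2f_1(x),x)$. Near $s=\lambda$ this adds $2f_1\gamma$ to $B$, and we choose $f_1$ so that $\tr_\gamma B|_{s=\lambda}$ agrees with its value for $g^-$. Then we add $\chi_2e^{2(s-f)}$ times the remaining difference of the induced metrics. This changes $B$ by a trace-free tensor. By (\ref{lin}) and (\ref{linH}) the resulting metric $g^+$ has $\scal=-n(n-1)+o(\ve)$, and the outward mean curvatures of the graph in $X^\pm$ satisfy
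\begin{equation}\label{jump}
H^-+H^+=2(n-1)+\ve(\bar m+m')/2+o(\ve)>2H_* .
\end{equation}
Finally we alter $g^+$ inside $\{s<s_1\}$ to make the boundary $\{s=s_e\}$ strictly mean convex. For large $s$, both $g^\pm$ equal $g_0+O(e^{-ns})$ in $C^1$, uniformly in $\lambda$.

\hd{Definition of $X$ and its neck:} We glue $X^-$ and $X^+$ along the graph to a compact oriented manifold $X$, on which $\theta$ is defined. Let $\tau$ be the signed distance from the seam, positive in $X^+$, so that $g^\pm=d\tau^2+g^\pm_\tau$. For $\ell_0>0$ let $\rho$ be $0$ on $\tau\le-\ell_0$, $\tau$ on $\tau\ge\ell_0$, and $(\tau+\ell_0)^2/4\ell_0$ in between. If $F^\pm$ are smoothly extended across the seam and agree on it, we put
\begin{equation}\label{glue}
F^\rho=F^-+\rho\cdot(F^+-F^-)/\tau .
\end{equation}
The scalar curvature of $d\tau^2+g^\rho_\tau$ has the form
\[\rho''\cdot\big(2(H^-+H^+)+O(\ell_0)\big)+G(\tau,x,\rho,\rho').\]
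Here $G$ is smooth, and it equals $\scal(g^-)$ for $(\rho,\rho')=(0,0)$ and $\scal(g^+)$ for $(\rho,\rho')=(\tau,1)$. With $\lambda$ fixed, we take $\ell_0$ small and then mollify $\rho$ on a much smaller scale. Since $\rho''\ge0$, the resulting smooth metric $g$ has $\scal\ge-n(n-1)-o(\ve)$ in the whole layer. By (\ref{jump}) there is some $\ell$, slightly below $\ell_0$, with
\begin{equation}\label{neck}
\scal>2H_*/\ell\quad\mbox{on the \emph{neck} }\{|\tau|\le\ell\}.
\end{equation}
On the neck, $g_\tau=(1+o(1))R^2\gamma$.

\hd{Definition of $k$:} Let $\tilde X$ be the infinite cyclic cover on which $\theta_1$ lifts to a real function. Let $z$ be the multiple of this function with $|dz|_\gamma=1$, let $e$ be its $\gamma$-gradient, and put $L=R^{1/4}$. We write $\bar p_1$ for the parallel form given by the mean value of $p_1$. As (\ref{sp}) is invariant under $k\mapsto-k$, we may assume $\bar p_1(e)\le0$. We choose trace-free symmetric tensors $U_0$, $U_1$ on $\T$, with $U_1$ parallel, such that
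\[\dv_\gamma U_0=\bar p_1-p_1,\qquad U_1(e,\cdot)=\delta\,dz-\bar p_1 .\]
They exist because $\dim\T\ge2$ and all conformal Killing fields of a flat torus are parallel. Note that $U_1(e,e)\ge\delta$.

Let $\chi$ be a fixed nonincreasing function of $s-\lambda$ which falls from $1$ to $0$ on $[\lambda-4,\lambda-3]$. Over $X^-$ we replace $P$ by
\begin{equation}\label{pin}
\chi P+\chi'\cdot\Big(\tfrac1{n-1}e^{(2-n)s}p_0\gamma+e^{(3-n)s}(U_0+zU_1)\Big).
\end{equation}
Over $X^+$ we use the same recipe with $P=0$, $p_0=0$, $p_1=0$ and $U_0=0$.

For $g_0$ we have $\dv(e^{2s}\gamma)=-(n-1)ds$, and $\dv(F(s)e^{2s}U)=F\dv_\gamma U$ if $U$ is trace-free. Hence, on $|z|\le L$, the new momentum density is $\chi J+\delta\chi'e^{(1-n)s}dz+o(\ve)$, and $\mu$ changes by $O(L^2R^{2-2n})=o(\ve)$. Condition (\ref{sp}) for $\pm\nu$ implies the same condition with $\chi J$ in place of $J$. So the new data satisfy (\ref{sp}) up to an error $C\delta\ve$ outside the \emph{bad set}
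\[\B=\{|z|\ge L-2\}\cup\{\mbox{points over $X^+$ with }s\le s_1\}.\]
We replace $h$ by $(h^2+2C\delta\ve)^{1/2}$, which does not increase $|\nabla^\perp h|$. Now (\ref{sp}) is strict on the closure of $\tilde X\setminus\B$. Near the neck and over $X^+$, $h$ is a constant between $n-1$ and $n-1+C\delta\ve$. Near the neck, $k=0$.

\hd{Definition of $\Sigma$:} Let $\Omega\subset\tilde X$ be a smooth domain with $\{|z|\le L-1\}\subset\bar\Omega\subset\{|z|\le L\}$, and let $\Gamma_{n-1}=\p\tilde X\cap\{z=0\}$. To $k$ we add a large multiple of $z\cdot g$, cut off so that it is supported in $\B$ and unchanged near $\p\Omega$. Then $H+\tr_{\p\Omega}k>0$ on $\p\Omega\cap\{z\ge0\}$ and $H-\tr_{\p\Omega}k>0$ on $\p\Omega\cap\{z\le0\}$.

Under these conditions, Eichmair's Plateau theorem [E], Th.1.1, provides an almost minimizing boundary $\p \mathcal E\cap\Omega$ spanning $\Gamma_{n-1}$, where the open set $\mathcal E$ lies on the side of $\p\Omega\cap\{z<0\}$. It is smooth up to $\Gamma_{n-1}$, apart from a compact singular set in $\Omega$ of Hausdorff dimension $\le n-8$. Its regular part $\Sigma$ has null expansion $H+\tr_\Sigma k=H-P(\nu,\nu)=0$ for the outward normal $\nu$ of $\mathcal E$.

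The construction also gives stability. With $A$ the second fundamental form,
\begin{equation}\label{mots}
\int_\Sigma2|\nabla\psi|^2+\big(\scal_\Sigma-2(\mu+J(\nu))-|A+k|_\Sigma|^2\big)\psi^2\ge0
\end{equation}
for all $\psi\in C_c^\infty(\Sigma\setminus\Gamma_{n-1})$, cf.\ [E] and [AEM]. Indeed, $\Sigma\times\R$ arises from graphs solving the regularized Jang equation, by letting the regularization tend to $0$ and translating vertically. The convergence is smooth near regular points. The Schoen--Yau identity [SY2] on these graphs, tested with $\psi$ times a long cut-off in $\R$, yields (\ref{mots}) in the limit.

The term $zU_1$ in (\ref{pin}) is there to keep $\Sigma$ from drifting away.

\begin{proposition}\label{conf}\emph{\textbf{(Confinement)}} If $\ell_0$ is small enough, then $|z|\le C_\delta$ at all points of $\Sigma$ near the neck.\end{proposition}

\noindent\textbf{Proof} Let $s_0>s_1$ and $\Lambda$ be large constants. For $y=s-s_0>0$ we set
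\begin{gather*}
F=e^{-(n-1)y}\big(2n-1-2(n-1)e^{-y/2}-\Lambda(1-\chi)\big),\\
\Psi=z-\int_s^\lambda\frac{e^{-s}F}{\sqrt{1-F^2}}\,ds ,
\end{gather*}
on both halves of $\tilde X$. For large $\lambda$ we have $|F|<1$. Since $1-F=O(y^2)$, we have $\Psi\to-\infty$ as $s\to s_0$. Also $\Psi\le z+1$ everywhere, and $|\Psi-z|\le1$ near the seam.

For $g_0$, the unit normal $\nabla\Psi/|\nabla\Psi|$ is $\sqrt{1-F^2}\,e^{-s}e+F\p_s$, with divergence
\[F'+(n-1)F=(n-1)e^{-(n-\frac12)y}-\Lambda|\chi'|e^{-(n-1)y}.\]
On the support of $\chi'$ this normal is $e^{-s}e+o(1)$. So by (\ref{pin}), for $z>0$, the null expansion of the level sets of $\Psi$ with respect to $g^\pm$ and $k$ is at least
\[(n-1)e^{-(n-\frac12)y}-Ce^{-ns}+|\chi'|e^{(1-n)s}\big(\delta z/2-C-\Lambda e^{(n-1)s_0}\big).\]
The term added to $k$ in $\B$ has the favorable sign. The constant in $Ce^{-ns}$ does not depend on $s_0$ or $\Lambda$. We fix $s_0$ so that the first term dominates the second. Then the expansion is positive for $z\ge z_0$, with $z_0$ independent of $\lambda$.

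At the seam, the product of the above normal with the outward normal of $X^\pm$ is $F+O(|\nabla f|)+O(\ve)$. We fix $\Lambda$ so large that this is negative. Then $\p_\tau\Psi$ jumps upwards across the seam, and we smooth $\Psi$ by (\ref{glue}). In the layer, the mean curvature of the level sets is $\rho''$ times a function with a positive lower bound, plus a smooth function of $(\tau,x,\rho,\rho')$. As for the scalar curvature, it stays positive when $\ell_0$ is small and $\rho$ is mollified finely enough.

Suppose that the maximum of $\Psi$ on $\bar{\mathcal E}\cap\{s>s_0\}$ exceeds $z_0+1$. It is attained at a point with $z>z_0$, hence at a point of $\p\mathcal E\cap\Omega$. The tangent cones there lie in a half space, so this point is regular. The level set of $\Psi$ touches $\mathcal E$ from outside, and so the expansion of $\Sigma$ is positive, a contradiction. This bounds $z$ from above. The lower bound follows on replacing $(z,k,\mathcal E)$ by $(-z,-k,\Omega\setminus\bar{\mathcal E})$, which preserves the form of (\ref{pin}). \qed

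\hd{Definition of $\C_j$:} On $\Sigma$ we put $V_0=2(\mu+J(\nu))-c$, with $c>0$ so small that
\begin{equation}\label{V0}
\begin{aligned}
V_0&>2|\nabla^\Sigma h|-\tfrac n{n-1}h^2 &&\mbox{outside }\B,\\
V_0&>2H_*/\ell &&\mbox{near the neck.}
\end{aligned}
\end{equation}
For a weight $\varphi$ and $0<i\le\infty$ let
\[\Sc_i(\varphi)=\scal-2\Delta\varphi-(1+1/i)|\nabla\varphi|^2 .\]
We call a unit speed curve \emph{$V$-unstable in $Z$} if it carries a Lipschitz function $\zeta$, vanishing at its ends and outside $Z$, with $\int4\zeta'^2<\int V\zeta^2$.

For $n-1\ge j\ge2$, the data $\C_j$ consist of a compact connected oriented $j$-manifold $Y_j\subset\Sigma$ and smooth functions $\varphi_j$, $V_j$ on $Y_j$. The boundary of $Y_j$ is a disjoint union $\Gamma_j\cup\p'Y_j$, where $\Gamma_j\subset\Gamma_{n-1}$ is a fiber of $(\theta_1,\dots,\theta_{n-j})$. We require:
\begin{itemize}
\item[(a)] $\Sc_{n-j}(\varphi_j)>V_j$ on $Y_j$.
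\item[(b)] $V_j\ge V_0$ on $Y_j\setminus\B$.
\item[(c)] There are a compact set $Z_j$ disjoint from $\Gamma_j$ and a neighborhood $\U_j$ of $\p'Y_j$, such that every curve in $Y_j$ from $\Gamma_j$ to $\U_j$ is $V_j$-unstable in $Z_j$.
\end{itemize}

\hd{Summary:} The boundary $\p'Y_j$ comes from cutting out singular sets. In Ch.3 we construct $\C_{n-1}\rhd\dots\rhd\C_2$ and use (c) to show that $\p'Y_2$ is empty. In Ch.4 we show that the surface $Y_2$ cannot exist.

\section{Hardy Potentials and $\C_j\rhd\C_{j-1}$}

In this chapter all data of Ch.2 are fixed, and constants may depend on them. We embed $\bar\Omega$ isometrically in a Euclidean space, to which all distances and balls refer. We write $\Delta_\varphi=\Delta+\nabla\varphi\cdot\nabla$.

\begin{proposition}\label{hardy}\emph{\textbf{(Hardy Potentials)}} Let $N\subset\bar\Omega$ be a $d$-dimensional submanifold with compact boundary $\Gamma$ and bounded mean curvature vector. Let $S$ be a compact set, disjoint from $N$, of Hausdorff dimension $\le d-7$. Let $\varphi,V,q$ be smooth on $N$, with $|\nabla\varphi|$ and $V$ bounded, and let $b\ge0$ be a function with $q\ge-b-C$. Assume that, for some $c>0$ and all $\psi\in C^\infty_c(N\setminus\Gamma)$,
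\[\mathcal Q(\psi):=\int(2|\nabla\psi|^2+q\psi^2)e^\varphi\ \ge\ \max\Big\{c\int\psi^2e^\varphi,\ \int\big(\tfrac9{10}b-C\big)\psi^2e^\varphi\Big\}.\]
Then there are a smooth function $V^\sharp\ge0$ on $N$, a constant $c'>0$, an open set $\U\supset S$ and a compact set $Z$ disjoint from $\Gamma$, such that
\[\mathcal Q(\psi)\ge\int(V^\sharp+c')\psi^2e^\varphi\]
and every curve in $N$ from $\Gamma$ to $\U$ is $(V+V^\sharp)$-unstable in $Z$.\end{proposition}

\noindent\textbf{Proof} If $S=\emptyset$ we take $V^\sharp=0$ and $\U=\emptyset$. So let $d\ge7$. We omit the factor $e^\varphi$ in integrals over $N$. Adding $\frac9{10}$ times $\mathcal Q(\psi)\ge\int2|\nabla\psi|^2-(b+C)\psi^2$ to the second assumed bound eliminates $b$. Together with the first bound this gives, for some $0<c_1\le\frac1{10}$,
\begin{equation}\label{two}
\mathcal Q(\psi)\ge\tfrac9{10}\int|\nabla\psi|^2-C\int\psi^2,\qquad\mathcal Q(\psi)\ge c_1\int|\nabla\psi|^2+\psi^2 .
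\end{equation}
We fix the following, before any covering of $S$ is chosen:
\begin{itemize}
\item $K=\sup|V|+40$, and $r_0>0$ with $dist(S,\Gamma)>3r_0$,
\item $u_0>2$ and a smooth function $\vartheta$ which is $0$ below $\log2$ and $\pi/2$ above $\log u_0$, with $2\vartheta'^2\le c_1/4$.
\end{itemize}
Put $\beta=d-\frac52$. Since $\beta-4>d-7$, we can cover $S$ by finitely many open balls $B_{r_i}(x_i)$, $x_i\in S$, with $\epsilon:=\sum r_i^{\beta-4}$ as small as we wish. Let $\U$ be their union, and put
\[u=1+\sum r_i^{\beta-4}|x-x_i|^{-\beta},\qquad v=\sum r_i^{\beta-4}|x-x_i|^{-\beta-2}.\]
For $r=|x-x_i|$, the bounds on the mean curvature and on $\nabla\varphi$ give
\[-\Delta_\varphi r^{-\beta}\ge\beta(d-2-\beta)r^{-\beta-2}-Cr^{-\beta-1}\ge r^{-\beta-2}-C .\]
So $-\Delta_\varphi u\ge v-1$ for small $\epsilon$. The substitution $\psi=u^{1/2}\tilde\psi$ yields the Hardy inequality
\begin{equation}\label{har}
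\int|\nabla\psi|^2\ge\int\Big(\frac14|\nabla\log u|^2+\frac v{2u}-\frac12\Big)\psi^2 .
\end{equation}
By H\"older's inequality $v\ge(u-1)^{1+2/\beta}\epsilon^{-2/\beta}$. Hence $v/2u\ge\frac14\epsilon^{-2/\beta}$ on $\{u\ge2\}$.

Let $\psi_1=\psi\cos\vartheta(\log u)$ and $\psi_2=\psi\sin\vartheta(\log u)$. For small $\epsilon$, (\ref{two}) and (\ref{har}) give
\begin{align*}
\mathcal Q(\psi_1)&\ge\int\big(\tfrac{c_1}4|\nabla\log u|^2+\tfrac{c_1}2\big)\psi_1^2,\\
\mathcal Q(\psi_2)&\ge\int\big(\tfrac9{40}|\nabla\log u|^2+K+1\big)\psi_2^2 .
\end{align*}
Since $\mathcal Q(\psi)=\mathcal Q(\psi_1)+\mathcal Q(\psi_2)-2\int\vartheta'^2|\nabla\log u|^2\psi^2$, the asserted inequality holds with $c'=c_1/2$ and
\[V^\sharp=\sin^2\vartheta(\log u)\cdot\big(\tfrac15|\nabla\log u|^2+K\big).\]

Let $Z$ be the closed $2r_0$-neighborhood of $S$. For small $\epsilon$ we have $u<2$ outside the $r_0$-neighborhood. Consider a curve from $\Gamma$ to $B_r(x_i)$, $r=r_i$, with arc length $t$ counted from the end in the ball. For $t\le r$ we have $u\ge2^{-\beta}r^{-4}>u_0$. Let $t_0>r$ be the first time with $u=u_0$. On $[0,t_0]$,
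\[V+V^\sharp\ge40+\tfrac15\big((\log u)'\big)^2 .\]
If $t_0\ge1$, we take $\zeta=\sin\pi t$ on $[0,1]$ and use $4\pi^2<40$.

If $t_0<1$, let $\zeta$ be $t/\sqrt r$ on $[0,r]$ and $\sqrt t$ on $[r,t_0]$, and let it fall linearly to $0$ on $[t_0,t_0+r_0]$. Then $\int4\zeta'^2\le\log\frac1r+C$. By the Cauchy--Schwarz inequality,
\[\int(V+V^\sharp)\zeta^2\ge\frac15\int_r^{t_0}t\big((\log u)'\big)^2dt-C\ge\frac{(4\log\frac1r-C)^2}{5\log\frac1r}-C .\]
The constants do not depend on the covering. As $\frac{16}5>1$, the curve is unstable in $Z$ once $\epsilon$, and hence $r$, is small. \qed

\hd{The step $\Sigma\rhd\C_{n-1}$:} We apply \ref{hardy} to $N=\Sigma$ and its singular set, with $\varphi=0$, $V=V_0$, $q=\scal_\Sigma-V_0$ and $b=|A|^2$. The hypotheses follow from (\ref{mots}), the Gauss equation and the boundedness of $k$.

The set $\Sigma\setminus\U$ is compact. We choose a compact smooth domain in $\Sigma$ that contains it in its relative interior, and let $Y_{n-1}$ be the component containing $\Gamma_{n-1}$. Then $\p'Y_{n-1}\subset\U$. The Dirichlet problem
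\begin{equation}\label{dir}
-2\Delta_\varphi\omega+(q-V^\sharp-c'/2)\,\omega=0,\qquad\omega=1\mbox{ on the boundary},
\end{equation}
is coercive, so it has a smooth positive solution. We put $\varphi_{n-1}=\log\omega$ and $V_{n-1}=V_0+V^\sharp$. Then $\Sc_1(\varphi_{n-1})=V_{n-1}+c'/2$, and (a), (b), (c) hold.

\hd{The step $\C_j\rhd\C_{j-1}$, for $j\ge3$:} Write $\varphi=\varphi_j$ and $i=n-j$. We change $\varphi$ in a collar of $\Gamma_j$, contained in $\B$ and disjoint from $Z_j$, so that $\Gamma_j$ is strictly mean convex for the weighted area $e^\varphi dA$. In this collar we lower $V_j$ to keep (a). This does not affect (b) or (c).

A generic fiber of $\theta_{n-j+1}$ in $Y_j$ is a hypersurface whose boundary consists of a torus $\Gamma_{j-1}\subset\Gamma_j$ and a part in $\p'Y_j$. We minimize the weighted mass among integral currents which have boundary $\Gamma_{j-1}$ in $Y_j\setminus\p'Y_j$. By the maximum principle the minimizer meets $\Gamma_j$ only in $\Gamma_{j-1}$. Near $\Gamma_{j-1}$ it is a smooth hypersurface with this boundary [HS]. In the interior its support is smooth, apart from a closed set of Hausdorff dimension $\le j-8$ [F]. No regularity at $\p'Y_j$ is needed.

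Let $N$ be the regular part. On $N$ we have $H=-\p_\nu\varphi$, so the Gauss equation gives
\[\Sc^N_\infty(\varphi)-\Sc^{Y_j}_\infty(\varphi)=-|A|^2-2Ric(\nu,\nu)+2\nabla^2\varphi(\nu,\nu).\]
Hence the stability inequality reads
\begin{equation}\label{stab}
\int_N\Big(2|\nabla\psi|^2+\big(\Sc^N_\infty(\varphi)-\Sc^{Y_j}_\infty(\varphi)-|A|^2\big)\psi^2\Big)e^\varphi\ge0 .
\end{equation}
Put $q=\Sc^N_i(\varphi)-V_j$ and $b=|A|^2$. Then $q\ge-b-C$. By (a), (\ref{stab}) and $|\nabla^N\varphi|\le|\nabla\varphi|$, we have $\mathcal Q(\psi)\ge\int(b+c)\psi^2e^\varphi$ for some $c>0$.

Let $Y^\circ$ be $Y_j$ with a thin open collar of $\p'Y_j$, contained in $\U_j$, removed. We apply \ref{hardy} with $V=V_j$ and with $S$ the set of singular points in $Y^\circ$. The set $N\cap Y^\circ\setminus\U$ is compact. As before, we enlarge it to a compact smooth domain in $N$ and let $Y_{j-1}$ be the component containing $\Gamma_{j-1}$. We solve (\ref{dir}) there and put
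\begin{gather*}
\varphi_{j-1}=\varphi+\log\omega,\qquad V_{j-1}=V_j+V^\sharp,\\
\U_{j-1}=\U_j\cup\U,\qquad Z_{j-1}=Z_j\cup Z .
\end{gather*}
Properties (b) and (c) are inherited or come from \ref{hardy}. Property (a) follows from
\begin{align*}
\Sc_\infty(\varphi_{j-1})&=V_{j-1}+\tfrac{c'}2+\tfrac1i|\nabla\varphi|^2+|\nabla\log\omega|^2\\
&>V_{j-1}+\tfrac1{i+1}|\nabla\varphi_{j-1}|^2 .
\end{align*}

\hd{The surface $Y_2$:} Suppose that $\p'Y_2\ne\emptyset$, and write $\varphi=\varphi_2$. A curve of least weighted length from $\Gamma_2$ to $\p'Y_2$ meets the boundary only at its ends, so it satisfies (\ref{stab}). With $\psi=e^{-\varphi/2}\zeta$ and (a) we get
\[\int V_2\zeta^2\le\int2\zeta'^2+2\varphi'\zeta\zeta'-\tfrac12\varphi'^2\zeta^2\le\int4\zeta'^2\]
for all $\zeta$ vanishing at the ends. This contradicts (c). Thus $Y_2$ is a compact surface whose whole boundary is the circle $\Gamma_2$.

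\section{Conformal Distance Functions}

From now on we write $\varphi=\varphi_2$ and $\Sc=\Sc_{n-2}(\varphi)$. Gradients, the Gauss curvature $K$ and the geodesic curvature $\kappa$ refer to $Y_2$. By (a), (b) and (\ref{V0}),
\begin{equation}\label{surf}
\Sc>2|\nabla h|-\tfrac n{n-1}h^2\ \mbox{ outside }\B,\qquad\Sc>2H_*/\ell\ \mbox{ near the neck.}
\end{equation}

Let $d\xi$ be the parallel unit one-form on $(\T,\gamma)$ dual to the direction of the circles $S^1\times\{pt\}$. Its period on $\Gamma_2$ is $\pm\sigma$. Choose a regular value $\tau_0$ of $\tau|_{Y_2}$, so close to $0$ that all our statements about the neck hold on $|\tau-\tau_0|\le\ell$. The part of $Y_2$ beyond $\{\tau=\tau_0\}$ is a homology between this level set and $\Gamma_2$. So the level set contains a circle $\gamma_0$ with $\int_{\gamma_0}d\xi\neq0$.

We cut $Y_2$ open along $\gamma_0$. On the two copies of $\gamma_0$, the functions $\kappa+\p_\nu\varphi$, formed with the outward normal, are opposite. Hence there is a component $Y$ for which the union $\p_0$ of its copies of $\gamma_0$ satisfies
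\[\int_{\p_0}(\kappa+\p_\nu\varphi)\,ds\ge0 .\]

Given a positive smooth function $\eta$, let $t$ be the distance from $\p_0$ in $(Y,\eta^2g)$ and put
\[I(t)=\int_{\p_0}(\kappa+\p_\nu\varphi)\,ds+\int_{\{dist\le t\}}(K-\Delta\varphi)\,dA .\]
We only consider values of $t$ for which $\{dist\le t\}$ is compact, differs from $Y$ and misses $\Gamma_2$. We use the theory of parallel curves of Fiala and Hartman, in the form of [SST], Ch.4, cf.\ [BH1], Ch.2. For almost every $t$ the level set $\gamma_t$ is piecewise smooth. Its $\eta^2g$-length $\mathcal L(t)$ extends to a left continuous function, which is the sum of a Lipschitz function and a nonincreasing function. Almost everywhere, $-\mathcal L'$ is at least the total geodesic curvature of the boundary of $\{dist>t\}$, corners included.

\begin{proposition}\label{mon}\emph{\textbf{(Monotonicity)}} For every Lipschitz function $a(t)\ge0$ we have, in the sense of distributions,
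\[(I-a\mathcal L)'-a(I-a\mathcal L)\ge\int_{\gamma_t}\frac1{2\eta}\Big(\Sc+\big(\tfrac n{n-1}a^2-2a'\big)\eta^2-2a|\nabla\eta|\Big)ds .\]\end{proposition}

\noindent\textbf{Proof} Both integrals in $I$ are unchanged when we replace $(g,\varphi)$ by $(\eta^2g,\varphi-\log\eta)$. Each component of $\{dist\le t\}$ has at least two boundary curves, so this set has Euler characteristic $\le0$. Let $\nu$ be the $g$-unit normal of $\gamma_t$ pointing to $\p_0$. The Gauss--Bonnet and divergence theorems for $\eta^2g$ give
\[-\mathcal L'\ge I-\int_{\gamma_t}(\p_\nu\varphi-\p_\nu\eta/\eta)\,ds .\]
By the coarea formula,
\[I'=\int_{\gamma_t}\frac{K-\Delta\varphi}\eta\,ds=\int_{\gamma_t}\frac1{2\eta}\Big(\Sc+\tfrac{n-1}{n-2}|\nabla\varphi|^2\Big)ds .\]
We combine these with $\mathcal L=\int_{\gamma_t}\eta\,ds$ and
\[\tfrac{n-1}{n-2}|\nabla\varphi|^2-2a\eta\,\p_\nu\varphi\ge-\tfrac{n-2}{n-1}a^2\eta^2 .\]
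The singular part of $\mathcal L'$ is $\le0$, and since $a\ge0$ it has the right sign. \qed

We apply \ref{mon} three times. If $\p Y=\p_0$, then $I$ tends to $2\pi\chi(Y)$ as $t$ tends to its maximum, where $\chi(Y)$ is the Euler characteristic.

\hd{Crossing the neck:} Take $\eta=1$ and $a=H_*t/\ell$ for $t\le\ell$. The curves $\gamma_t$ lie in $|\tau-\tau_0|\le\ell$, so by (\ref{surf}) the integrand in \ref{mon} is positive. As $I(0)\ge0$, the function $e^{-\int a}(I-a\mathcal L)$ is positive and increasing for $t>0$.

If $Y$ were exhausted by time $\ell$, we would get $\chi(Y)>0$. Then $\gamma_0$ would bound a disc within $|\tau-\tau_0|\le\ell$, which contradicts $\int_{\gamma_0}d\xi\ne0$. So $Y$ is not exhausted. Writing $I_*$ and $\mathcal L_*$ for the values at $t=\ell$, we obtain
\begin{equation}\label{star}
I_*>H_*\mathcal L_* .
\end{equation}
In the next two steps $\eta$ is constant on this collar. We may therefore continue from its inner boundary, at $t=\eta\ell$, with $I=I_*$ and $\mathcal L=\eta\mathcal L_*$.

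\hd{$Y$ is a disc outside $\B$:} Put $D=\lambda-s(m_1)$ and $g'=\min\{1,h/(n-1)\}^2g$. By \ref{conf}, the collar lies in $|z|\le C_\delta$. A path from the collar to $\{s\le s_1\}$ over $X^+$ has $g'$-length at least $\lambda-s_1-o(1)$. A path to $\{|z|\ge L-2\}$ has $g'$-length at least a fixed multiple of $L=e^{\lambda/4}$, since $|\nabla z|$ is bounded and $h$ is bounded below, uniformly in $\lambda$.

So the collar has $g'$-distance $>D$ from $\B$. Smoothing a truncated distance function, we find a smooth function $d\le D$ on $Y$ with $d=D$ on the collar, $d<0$ on $\B$ and $|\nabla d|\le\min\{1,h/(n-1)\}$. On $\{d>0\}$ we put
\[y=\frac{(n-1)^2}{\sinh^2(nd/2)},\qquad\eta=\sqrt{h^2+y}.\]
Then
\[|\nabla y|=\tfrac n{n-1}\,y\sqrt{(n-1)^2+y}\;|\nabla d|\le\tfrac n{n-1}\,y\,\eta .\]
Hence $2|\nabla\eta|\le2|\nabla h|+\frac n{n-1}y$, and (\ref{surf}) gives $\Sc+\frac n{n-1}\eta^2-2|\nabla\eta|>0$. On the collar, $y=(n-1)m_1\ve+o(\ve)$, so
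\[\eta\le n-1+(m_1+C\delta)\ve/2<H_*\]
for small $\delta$. By (\ref{star}) and \ref{mon} with $a=1$, the function $e^{-t}(I-\mathcal L)$ is positive and increasing for $t\ge\eta\ell$.

Since $\eta$ grows like $1/d$, the metric $\eta^2g$ is complete on $\{d>0\}$. If $Y$ had a point with $d\le0$, then $t$ would be unbounded and $I\to\infty$. This is impossible, as $K-\Delta\varphi$ is bounded on the compact surface $Y$. So $Y$ avoids $\B$, and in particular $\Gamma_2$. Letting $t$ tend to its maximum, we get $\chi(Y)>0$. Thus $Y$ is a disc.

In particular $\gamma_0$ is null-homologous in $X$, so all $d\theta_i$ have period $0$ on it. Its class in $H_1(\T)$ is therefore a nonzero multiple of $[S^1]$. The parallel curves in the collar are homologous to $\gamma_0$ there. Integrating $d\xi$ over them gives
\begin{equation}\label{len}
\mathcal L_*\ge(1-o(1))R\sigma .
\end{equation}

\hd{The sharp estimate:} Now take $\eta=h$, and let $h_*$ be its constant value on the collar. Let $l$ be the maximum of $t$ on $Y$. For $t\ge h_*\ell$ we choose
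\[a=\tanh\Big(\frac{n\,(l-t)}{2(n-1)}\Big).\]
Then $\frac n{n-1}a^2-2a'=\frac n{n-1}$ and $0\le a\le1$. The bracket in \ref{mon} is thus at least $\Sc+\frac n{n-1}h^2-2|\nabla h|$, which is positive by (\ref{surf}). So the cost of the conformal change is paid exactly by the gradient term in (\ref{sp}).

Put $x=1-a(h_*\ell)^2$, so that $\exp(-\int_{h_*\ell}^la\,dt)=x^{(n-1)/n}$ and $a(h_*\ell)\le1-x/2$. As $I\to2\pi$ for $t\to l$, monotonicity gives
\[I_*-(1-x/2)\,h_*\mathcal L_*\le2\pi x^{(n-1)/n}.\]
We use $h_*\ge n-1$ and Young's inequality in the form
\[4\pi x^{(n-1)/n}\le(4\pi/n)^n\mathcal L_*^{1-n}+(n-1)x\mathcal L_* .\]
Together with (\ref{star}) this yields
\[2(H_*-h_*)<\Big(\frac{4\pi}{n\mathcal L_*}\Big)^n .\]
The left side is at least $(m_2-C\delta)\ve$. By (\ref{len}), the right side is at most $(1+o(1))m_0\ve$. Since $m_2>m_0$, this is a contradiction for small $\delta$ and large $\lambda$. The Theorem follows. \qed

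\end{document}
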